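\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\begin{center}
{\Large\bf Dense mapping class group orbits for compact simple Lie groups,\\[2pt] and the hyperelliptic obstruction in genus two}
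\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give necessary and sufficient conditions for a representation of a closed surface group into a compact, simply connected, simple Lie group $K$ of rank at least two to have a dense mapping class group orbit in the character variety. In genus $g\geq 3$ the image must be dense, and the eigenvalues along simple closed curves must obey a nonresonance condition. This holds for every such $K$, including $F_4$ and $E_8$. In genus two there is exactly one further obstruction, which comes from the hyperelliptic involution. This solves a problem of Goldman for these groups in every genus $g\geq2$, except for $\Sp(2)$ and $G_2$ in genus two, which we do not settle. We also characterize the symplectic volume among the invariant probability measures, and obtain an explicit density test for $\SU(n)$.
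\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with individual orbits of the mapping class group on moduli spaces of flat connections. Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\pi$ and mapping class group $\Gamma$. For a compact connected Lie group $K$, the group $\Gamma$ acts on the character variety
\begin{equation}
X:=\Hom(\pi,K)/K
\end{equation}
and preserves its symplectic volume. The action is ergodic on each component. This was shown by Goldman \cite{Go3} for $\SU(2)$ and by Pickrell and Xia \cite{PX} in general. Almost every orbit is therefore dense in its component, but ergodicity says nothing about a given representation. Goldman \cite[Problem 2.7]{Go4} asked for necessary and sufficient conditions on a representation for its orbit to be dense.

For $K=\SU(2)$, Previte and Xia \cite{PrX} proved that a dense image is enough. Orbit closures have also been studied for Deroin--Tholozan representations \cite{BFM} and, for all compact groups, for the action of the automorphisms of a free group \cite{CDM,AG}. A recent survey is \cite{CMS}. For surface groups the answer of Previte and Xia cannot hold for all $K$. Indeed, Koberda and Santharoubane \cite{KS} used quantum representations to produce representations with infinite image that send every simple closed curve to an element of finite order; see \cite{DGS} for the density of quantum representations in projective unitary groups. We know of no published solution of Goldman's problem for a simple group of rank at least two.

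Our goal is to give such a solution. Throughout, $K$ is compact, simply connected and simple, of rank $r\geq2$. For a non-trivial character $\chi$ of a maximal torus $T$, let $K_\chi$ be the set of elements conjugate into $\ker\chi$. A finite union of such sets is called a \emph{resonance locus}. We consider three conditions on $\rho:\pi\to K$.
\begin{itemize}
\item[(D)] The image of $\rho$ is dense in $K$.
\item[(N)] For every resonance locus $\mathcal N$, the group $\Gamma$ is generated by the Dehn twists about those nonseparating simple closed curves $c$ for which $\rho(c)\notin\mathcal N$.
\item[(H)] If $g=2$, then the hyperelliptic involution does not carry the flat vector bundle of $\rho$ to its dual.
\end{itemize}
The vector bundle in (H) is formed with the representation $V$ of $K$ specified in \S\ref{ss:V}. Theorem \ref{T:main} states that \emph{the orbit of $\rho$ is dense if and only if} (D), (N) \emph{and} (H) \emph{hold}. The only cases excluded are $K=\Sp(2)$ and $K=G_2$ with $g=2$.

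Condition (N) holds, for example, if the holonomy along each of the $2g+1$ Humphries curves generates a dense subgroup of a maximal torus. Condition (H) does not follow from the other two. For every $n\geq3$ we construct $\SU(n)$-representations in genus two that satisfy (D) and (N) and whose orbits are not dense.

The proof uses the twist flows of Goldman \cite{Go2}. These are the flows of the degenerate integrable system whose Hamiltonians are the class functions of the holonomy along a curve. The Dehn twist acts by translations on the invariant tori of this system. The idea of replacing Dehn twists by these flows is taken from the proofs of ergodicity in \cite{Go3,PX,GX}. There it is enough to know that the flows span the tangent space almost everywhere. We need this at the generic point of an invariant subvariety, which might have measure zero.

To obtain it, we read off products of matrix entries from the traces along repeatedly twisted curves. This device is due to Bridgeman, Canary and Labourie \cite{BCL}, who used it for Hitchin representations in genus at least three. It requires the entries to be non-zero, which in their setting follows from positivity. We deduce it instead from a self-similarity: an arc that joins two curves and crosses a third one is equivalent, under the mapping class group, to each of its two halves. The same principle isolates the hyperelliptic case.

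\subsubsection*{Layout}
Section \ref{S:back} fixes notation and recalls the twist flows. In Section \ref{S:pos} we prove that, on a nonresonant invariant subvariety, the eigenvectors attached to disjoint curves are generically in general position (Proposition \ref{P:pos}). In Section \ref{S:rig} we deduce that such a subvariety is either the whole space or hyperelliptic (Theorem \ref{T:sub}). Section \ref{S:orb} passes from the Zariski topology to the ordinary one. Open questions are listed in Section \ref{S:end}, and three technical lemmas are proved in Appendix \ref{S:app}.

\medskip
The main results are the density criterion (Theorem \ref{T:main}), the characterization of the symplectic volume (Theorem \ref{T:meas}), and the test for $\SU(n)$ together with the examples in genus two (\S\ref{ss:SU}).

\section{Twist flows and resonances}\label{S:back}

We collect here the notation and the known facts that will be used. From now on we assume that
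\begin{equation}\label{excl}
K\neq\Sp(2),\,G_2\quad\text{if } g=2 .
\end{equation}
A \emph{curve} means a nonseparating simple closed curve, unless stated otherwise.

\subsection{A small representation of $K$}\label{ss:V}

Write $\fk$ and $\ft$ for the Lie algebras of $K$ and $T$, and $W$ for the Weyl group. The set $K_\chi$ is real algebraic, since it is the zero set of the class function $\prod_{w\in W}(w\chi-1)$. An element that lies in no $K_\chi$ is called \emph{nonresonant}. Its powers are dense in a maximal torus.

Let $V$ be the vector representation if $K$ is $\SU(n)$, $\Sp(n)$, or $\Spin(n)$ with $n\geq7$. For $G_2,F_4,E_6,E_7,E_8$, let it be an irreducible representation of dimension $7,26,27,56,248$, respectively. In all cases the non-zero weights form one $W$-orbit $\Psi$, with $|\Psi|\geq3$, and they have multiplicity one. The zero weight space $V_0$ has dimension $2$ for $F_4$, dimension $8$ for $E_8$, and dimension at most $1$ otherwise.

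Fix an invariant Hermitian product and unit weight vectors $v_\alpha$, $\alpha\in\Psi$. For $J\subset\Psi$, let $U_J$ be the span of the $v_\alpha$ with $\alpha\in J$. Let $P$ and $P_0$ be the orthogonal projections onto $U_\Psi$ and $V_0$. The \emph{main block} of an operator $m$ is $PmP$, with entries $m_{\alpha\beta}$.

Choose a cocharacter $\lambda:\C^\times\to T_\C$ on which no element of $\Psi$ vanishes. It gives a decomposition $V=V^+\oplus V_0\oplus V^-$. For a subspace $U\subset V$, put
\begin{equation}
U_\infty:=\lim_{z\to\infty}\lambda(z)U .
\end{equation}
This space is spanned by the top $\lambda$-components of the vectors of $U$. It is the direct sum of its intersections with $V^+$, $V_0$ and $V^-$.

\begin{lemma}\label{L:mom}
Let $m\in K$. Then no $v_\alpha$ belongs to $mV_0$. If $V_0\cap mV_0=0$, then every non-zero vector of $mV_0$ has non-zero components in both $V^+$ and $V^-$.
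\end{lemma}
\begin{proof}
We have $\fk V_0\perp V_0$. So every $u\in mV_0$ satisfies $\langle\xi u,u\rangle=0$ for all $\xi\in\fk$. Taking $\xi\in\ft$ gives $\sum_\alpha|u_\alpha|^2\alpha=0$, and both claims follow.
\end{proof}

\subsection{The representation variety and its twist flows}

Put $R:=\Hom(\pi,K)$, a compact real algebraic set. A subset of $R$ is called \emph{invariant} if it is preserved by conjugation and by the group $\Aut^+(\pi)$ of orientation-preserving automorphisms. The space $R$ is connected, and the set $R^\circ$ of representations with finite centralizer is dense in it \cite{Li,Ra}. Moreover, $R^\circ$ is a manifold with tangent spaces $Z^1(\pi,\fk)$, and $R^\circ/K$ is a symplectic orbifold with tangent spaces $H^1(\pi,\fk)$ \cite{Go1}. We use the theorem of Pickrell and Xia in the following form.

\begin{theorem}[\cite{PX}]\label{T:PX}
The action of $\Gamma$ on $X$ is ergodic for the symplectic volume. In particular, a closed invariant subset of $R$ with non-empty interior equals $R$.
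\end{theorem}

Given a curve $c$, choose standard generators of $\pi$ whose first member is $c$, and write $\rho=(A,B,\dots)$. For $t$ commuting with $A$, the \emph{twist of $\rho$ along $c$ by $t$} is $(A,Bt,\dots)$. It is obtained by cutting the flat bundle along $c$ and regluing it by $t$. The Dehn twist $\tau_c$ corresponds to $t=A$. For a real class function $h$ on $K$, the \emph{twist flow}
\begin{equation}\label{flow}
(A,B,\dots)\longmapsto\bigl(A,\,B\exp(s\nabla h(A)),\dots\bigr),\qquad s\in\R,
\end{equation}
projects, up to sign, to the Hamiltonian flow of $h(\rho(c))$ \cite{Go2}. See \cite{FF} for these flows on the quasi-Poisson double of $\mathrm U(n)$. We only use polynomial class functions.

If $A$ is nonresonant, then the closure of the $\tau_c$-orbit of $\rho$ is the torus of all twists along $c$. In particular, it contains the flow lines \eqref{flow}.

The representations $(A,B,B,A,1,\dots,1)$ show that every pair $(A,B)$ occurs. Since $K$ has a dense subgroup with two generators \cite{Ku}, representations with dense image exist. A subgroup fails to be dense exactly when it fixes a non-zero vector in some non-trivial irreducible representation of $K$. Hence (D) fails precisely on a countable union of proper invariant algebraic subsets of $R$.

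\subsection{Hyperelliptic representations}

Let $g=2$. The hyperelliptic involution $\iota$ is central in $\Gamma$. Up to isotopy, it reverses every nonseparating simple closed curve and preserves every oriented separating one \cite{HS}. Let $\cV$ be the flat bundle with fibre $V$ defined by $\rho$. We call $\rho$ \emph{hyperelliptic} if $\iota^*\cV\simeq\cV^*$, that is, if
\begin{equation}\label{hyp}
\tr_V\rho(\iota w)=\overline{\tr_V\rho(w)},\qquad\forall w\in\pi .
\end{equation}
Condition (H) says that $\rho$ is not hyperelliptic. The hyperelliptic representations form an invariant algebraic subset of $R$, which is proper by Lemma \ref{L:nothyp}.

\section{General position of the eigenvectors}\label{S:pos}

In this section and the next we study the following class of subvarieties.

\begin{definition}
An irreducible invariant real algebraic set $Z\subset R$ is \emph{admissible} if it contains a representation with dense image, and there is no pair $(c,\chi)$ such that $\rho(c)\in K_\chi$ for all $\rho\in Z$.
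\end{definition}

\subsection{Generic points and barbells}

Fix an admissible $Z$. Let $\Bbbk\subset\R$ be a countable field that contains the real algebraic numbers and the coefficients of generators of the ideal of $Z$. For dimension reasons, $Z$ is not a countable union of proper algebraic subsets. So we may fix a \emph{generic point} $\rho\in Z$, meaning that every polynomial over $\Bbbk$ that vanishes at $\rho$ vanishes on $Z$. Then $\rho$ is a smooth point of $Z$, its image is dense, and its holonomy along every curve is nonresonant.

For $\varphi\in\Aut^+(\pi)$, the point $\rho\circ\varphi$ is generic as well. Hence some automorphism of the field $\C$ fixes the algebraic numbers and takes the coordinates of $\rho$ to those of $\rho\circ\varphi$. This has the following consequence, which we call \emph{homogeneity}.
\begin{quote}
An algebraic property of the holonomies along a configuration of curves and arcs, not referring to a particular labelling of the eigenvalues, depends only on the topological type of the configuration.
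\end{quote}

A \emph{barbell} $(d,e,c)$ consists of two disjoint curves $d,c$ with connected complement, and a simple arc $e$ from $d$ to $c$ that meets them only at its ends. Its neighbourhood is a pair of pants with connected complement. So all barbells have the same topological type, and so do their reverses. On each curve $c$ we choose an orientation, a base point, and a frame of the principal bundle in which the holonomy $A_c$ lies in $T$. Parallel transport along $e$ is then an element $m(e)\in K$.

A \emph{triple} consists of three disjoint curves $d,\eta,c$, and a simple arc from $d$ to $c$ that crosses $\eta$ once and meets $d,c$ only at its ends. If $g\geq3$, we require that $d\cup\eta\cup c$ has connected complement. If $g=2$, we require this of any two of the three curves. The two halves of the arc give barbells $(d,e'',\eta)$ and $(\eta,e',c)$, with transports $m''$ and $m'$. Twisting the arc $k$ times about $\eta$ gives barbells $(d,e_k,c)$ with
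\begin{equation}\label{mk}
m(e_k)=m'A_\eta^k\,m'',\qquad k\in\Z .
\end{equation}
Every barbell occurs as either half of some triple. We shall often use that the powers $A_\eta^k$ are Zariski dense in $T_\C$.

Our aim is the following statement, which is proved in \S\ref{ss:pos}.

\begin{proposition}\label{P:pos}
For every barbell, all entries of the main block of $m(e)$ are non-zero.
\end{proposition}

\subsection{Invariants of a side of a curve}

Given a barbell, identify the fibres at its two ends by parallel transport. We write $v_\alpha^c$, $U_J^c$, $V_0^c$ and $v_\beta^d$, $U_J^d$, $V_0^d$ for the weight vectors and subspaces defined by the two frames. For $J\subset\Psi$, viewed at the end $c$, define its set of \emph{neighbours} $N(J)$ and the number $\kappa(J)$ by
\begin{equation}
N(J):=\{\beta\in\Psi\mid v^d_\beta\not\perp U_J^c\},\qquad \kappa(J):=\dim(U_J^c\cap V_0^d).
\end{equation}
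Thus $U_J^c\subset U^d_{N(J)}\oplus V_0^d$. By Lemma \ref{L:mom}, every weight has a neighbour. Finally, let $H$ be the closed subgroup generated by $A_c$ and $D:=m(e)A_d\,m(e)^{-1}$. It is connected, and its Lie algebra is generated by $\ft$ and the centralizer of $D$ in $\fk$.

\begin{lemma}\label{L:ind}
Fix a curve $c$, a frame on it, and one of its sides. Then $H$, $|N(J)|$ and $\kappa(J)$ are the same for all barbells attached to $c$ on that side.
\end{lemma}
\begin{proof}
The mapping class group of the surface cut along $c$ acts transitively on these barbells. This surface has positive genus, so the group is generated by Dehn twists about curves $\eta$ that are nonseparating in $\Sigma$ \cite[\S4.4]{FM}. It is therefore enough to compare a barbell with its images under $\tau_\eta^k$. For these, $D$ is the value at $t=A_\eta^k$ of a regular map $t\mapsto D(t)$ on $T_\C$.

Restrict to the Zariski open set where $D(t)$ is regular semisimple and distinct weights of $V$ take distinct values on it. Consider there the integers $|N(J)|$ and $-\kappa(J)$ for all $J$. Add to this list, for each root of $K$, the integer that is $1$ if it is a root of the Lie algebra generated by $\ft$ and the centralizer of $D(t)$, and $0$ otherwise. All these functions of $t$ are lower semicontinuous in the Zariski topology. So they attain their maxima simultaneously at some $t=A_\eta^k$. By homogeneity, their sum at $t=A_\eta^k$ does not depend on $k$. Hence each of them is maximal for every $k$.
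\end{proof}

\begin{lemma}\label{L:gen}
For every barbell we have $H=K$. In particular, $V_0^c\cap V_0^d=0$.
\end{lemma}
\begin{proof}
Let $H^\pm(c)$ be the groups attached by Lemma \ref{L:ind} to the two sides of $c$. The fundamental group of the surface cut along $c$, based on one side, is generated by $c$ and the loops defined by barbells on that side. So $H^\pm(c)$ is the closure of its holonomy group. The holonomy of a loop that crosses $c$ once conjugates one of these two groups to the other.

Take a triple, with $e'$ on the side $+$ of $\eta$. The group of the barbell $(\eta,e',c)$ contains the holonomy of $d$ transported along $e_0$, by Lemma \ref{L:ind} applied at $c$. In the frame of $\eta$, this says that $m''A_d\,m''^{-1}\in H^+(\eta)$. Thus $H^-(\eta)\subset H^+(\eta)$, and equality holds by symmetry. It follows that $\rho(\pi)$ normalizes $H^+(\eta)$. Since $\rho(\pi)$ is dense and $K$ is simple, $H^+(\eta)=K$.
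\end{proof}

The next lemma controls the zero weight space.

\begin{lemma}\label{L:zero}
\textup{(i)} For every barbell and every $J$, we have $\kappa(J)\leq|J|/3$.

\textup{(ii)} In a triple, transport all subspaces to the frame of $\eta$. Then the sum $V_0+tV_0^d+V_0^c$ is direct for all $t$ in a non-empty Zariski open subset of $T_\C$.
\end{lemma}
\begin{proof}
(i) View $J$ at the end $d$ of a triple, and put $U:=U_J^d$ and $\kappa:=\kappa(J)$. By Lemma \ref{L:ind} and \eqref{mk},
\[
\dim(U\cap V_0)=\kappa=\dim(A_\eta^kU\cap V_0^c),\qquad\forall k\in\Z.
\]
Hence $\dim(tU\cap V_0^c)\geq\kappa$ for all $t\in T_\C$, and so $\dim(U_\infty\cap V_0^c)\geq\kappa$. By Lemmas \ref{L:mom} and \ref{L:gen}, this intersection projects injectively into both $U_\infty\cap V^+$ and $U_\infty\cap V^-$. Also $U\cap V_0\subset U_\infty\cap V_0$. Therefore $|J|=\dim U_\infty\geq3\kappa$.

(ii) By the same two lemmas, the sum $U:=V_0+V_0^d$ is direct, $U_\infty\subset V^+\oplus V_0$, and $U_\infty\cap V_0^c=0$. So the sum is direct for $t=\lambda(z)$ with $z$ large, and this is an open condition on $t$.
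\end{proof}

\subsection{Proof of Proposition \ref{P:pos}}\label{ss:pos}

Let $s$ be the least number of neighbours of a single weight. By homogeneity it is the same at both ends of every barbell. Suppose that $s<|\Psi|$.

\medskip\noindent\emph{Step 1: tight sets.}
In a triple we have
\begin{equation}\label{laurent}
(m'tm'')_{\alpha\beta}=\sum_{\gamma\in\Psi}m'_{\alpha\gamma}m''_{\gamma\beta}\,\gamma(t)+(m'P_0m'')_{\alpha\beta}.
\end{equation}
Choose $k$ so that none of these Laurent polynomials vanishes at $t=A_\eta^k$ unless it vanishes identically. Take a weight $\beta$ at $d$ that has exactly $s$ neighbours along $e_k$, and let $J$ be its set of neighbours at $\eta$. Then $|J|\geq s$, whereas $J$ has at most $s$ neighbours at $c$. Consequently,
\begin{equation}
\delta:=\min\bigl\{|N(J)|-|J|\;\big|\;J\neq\emptyset,\ N(J)\neq\Psi\bigr\}\leq0 .
\end{equation}
Call $J$ \emph{tight} if it attains this minimum. By Lemma \ref{L:ind}, tightness depends only on the side of the curve. By homogeneity, $\delta$ and the least cardinality $n$ of a tight set are the same for all sides of all curves. We need two properties.
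\begin{itemize}
\item[(a)] If $J$ is tight at one end of a barbell, then $\Psi\setminus N(J)$ is tight at the other end, and its set of neighbours is $\Psi\setminus J$. Indeed, its neighbours lie in $\Psi\setminus J$, and the minimality of $\delta$ forces equality.
\item[(b)] If two tight sets at the same side intersect, then their intersection is tight. Indeed, $|N(J)|-|J|$ is submodular, and it is at least $\delta$ on the union, even if the union has all of $\Psi$ as neighbours.
\end{itemize}

\noindent\emph{Step 2: a pair of pants.}
Take a pair of pants with connected complement and boundary curves $c_1,c_2,c_3$. Join them to an interior point by a tripod, and transport everything to that point. Any two legs form a barbell, and the transported holonomies can be assumed to satisfy $A_1A_2A_3=1$. We use the superscripts $1,2,3$ for the three frames.

Let $J_1$ be tight at $c_1$ with $|J_1|=n$. Let $I_2$ and $I_3$ be its sets of neighbours at $c_2$ and $c_3$, so that $|I_2|=|I_3|=n+\delta\leq n$. Applying (a) from $c_1$ to $c_2$, and then from $c_2$ to $c_3$, we obtain a tight set $J_3$ at $c_3$ whose set of neighbours at $c_2$ is $I_2$. In particular, $|J_3|=n$. The set $\Psi\setminus I_3$ is also tight at $c_3$. By (b) and the minimality of $n$, either $J_3\subset I_3$ or $J_3\cap I_3=\emptyset$.

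\medskip\noindent$\bullet$ \emph{Case 1: $J_3\subset I_3$.}
Then $\delta=0$, and $I_3=J_3$ is tight. Its set of neighbours at $c_1$ has $n$ elements and contains $J_1$, so it equals $J_1$. Since $A_i$ is the identity on $V_0^i$, we get
\[
(A_3-1)U^1_{J_1}\subset U^3_{I_3},\qquad (A_1-1)U^3_{I_3}\subset U^1_{J_1}.
\]
So the non-zero space $U^1_{J_1}+U^3_{I_3}$ is invariant under $A_1$ and $A_3$. It lies in $U^1_{J_1}\oplus V_0^1$, which is a proper subspace because $n=|I_3|<|\Psi|$. This contradicts Lemma \ref{L:gen}.

\medskip\noindent$\bullet$ \emph{Case 2: $J_3\cap I_3=\emptyset$.}
Then $U^1_{J_1}\perp U^3_{J_3}$. For vectors $u_1,u_3$ in these two spaces, we have $\langle A_2u_3,u_1\rangle=\langle A_3^{-1}u_3,A_1u_1\rangle=0$. Hence
\[
\langle(A_2-1)u_3,u_1\rangle=0 .
\]
Both spaces lie in $U^2_{I_2}\oplus V_0^2$. The operator $A_2-1$ is invertible on the first summand and zero on the second. So the dimensions of their projections to $U^2_{I_2}$ add up to at most $|I_2|\leq n$. One of the two spaces therefore meets $V_0^2$ in dimension at least $n/2$. This contradicts Lemma \ref{L:zero}(i). \qed

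\section{Invariant subvarieties}\label{S:rig}

We keep the generic point $\rho$ of an admissible subvariety $Z$, with flat bundle $\cV$. We now examine to what extent $\cV$ is determined by the conjugacy classes of its holonomies along curves.

\subsection{Comparison of two local systems}

Let $\Lambda$ be $\C$ or $\C[\varepsilon]/(\varepsilon^2)$. Let $\cV^\dagger$ be a local system of free $\Lambda$-modules whose holonomy along every curve is conjugate to that of $\cV\otimes\Lambda$. On each curve $c$, choose a frame of $\cV^\dagger$ in which the holonomy is $A_c$. Such a frame can be changed by any invertible operator that is diagonal on $U_\Psi$ and preserves $V_0$. Write $n(e)$ for the transport in $\cV^\dagger$, and put
\begin{equation}
q(e)_{\alpha\beta}:=n(e)_{\alpha\beta}/m(e)_{\alpha\beta}\in\Lambda .
\end{equation}

A \emph{closing arc} of a barbell $(d,e,c)$ is an arc $e^*$ from $c$ to $d$ such that $e\cup e^*$ is a simple closed curve crossing each of $c$ and $d$ once. This curve and its twists about $c$ and $d$ are nonseparating. Therefore
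\[
\tr\bigl(A_c^k\,n(e)A_d^l\,n(e^*)\bigr)=\tr\bigl(A_c^k\,m(e)A_d^l\,m(e^*)\bigr),\qquad\forall k,l\in\Z .
\]
Distinct weights take distinct values on $A_c$ and on $A_d$. Comparing coefficients gives
\begin{equation}\label{star}
q(e)_{\alpha\beta}\,q(e^*)_{\beta\alpha}=1,\qquad\forall\alpha,\beta\in\Psi .
\end{equation}
Every barbell has a closing arc, so the entries of $q(e)$ are units.

\begin{proposition}\label{P:glue}
Suppose that, for every triple,
\begin{equation}\label{const}
q(e_k)\ \text{does not depend on } k .
\end{equation}
Then $\cV^\dagger\simeq\cV\otimes\Lambda$. If $g\geq3$, then \eqref{const} always holds.
\end{proposition}
\begin{proof}
If $g\geq3$, the complement of a triple is connected. So the barbells $(d,e_k,c)$ have a common closing arc disjoint from $\eta$, and \eqref{const} follows from \eqref{star}. We prove the first claim in three steps.

\medskip\noindent\emph{Step 1.}
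Take a triple, and write $n',n'',q',q''$ for the matrices of its halves and $q:=q(e_k)$. By Zariski density, $(n'tn'')_{\alpha\beta}=q_{\alpha\beta}(m'tm'')_{\alpha\beta}$ for all $t\in T_\C$. In view of \eqref{laurent}, this gives $q'_{\alpha\gamma}q''_{\gamma\beta}=q_{\alpha\beta}$ for all $\gamma$. After diagonal changes of the three frames, all entries of $q'$, $q''$ and $q$ therefore equal $1$. The constant terms then give
\[
(Pn'P_0)(P_0n''P)=(Pm'P_0)(P_0m''P).
\]
By Lemma \ref{L:gen}, $Pm'P_0$ is injective on $V_0$, and $P_0m''P$ maps onto $V_0$. So the two factorizations differ by an automorphism of $V_0\otimes\Lambda$. Absorbing it in the frame at $\eta$, we obtain
\begin{equation}\label{half}
Pn'=Pm',\qquad n''P=m''P .
\end{equation}

Frames in which the main blocks of $n(e)$ and $m(e)$ agree are unique on $U_\Psi$ up to a common scalar. Since every barbell is the first half of a triple, we have also shown the following for every barbell:
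\begin{equation}\label{Q}
Pn(e)P=Pm(e)P\ \Longrightarrow\ P_0\,n(e)P=YP_0\,m(e)P\ \text{ for some } Y\in\mathrm{GL}(V_0\otimes\Lambda).
\end{equation}

\noindent\emph{Step 2.}
By \eqref{Q}, we can change the frame at $c$ on $V_0$ so that $n'P=m'P$, while keeping \eqref{half}. Then $E:=n'-m'$ satisfies $E=P_0EP_0$. Applying \eqref{Q} to $e_k$, we find an operator $Y_k$ on $V_0\otimes\Lambda$ such that
\[
\bigl(E-(Y_k-1)P_0\,m't\bigr)\,m''P=0,\qquad t=A_\eta^k .
\]
Take adjoints, for each power of $\varepsilon$ separately. In the frame of $\eta$, this shows that the image of $E^*$, which lies in $V_0$, is contained in $V_0^c+tV_0^d$. For suitable $k$, Lemma \ref{L:zero}(ii) gives $E=0$. Thus $n'=m'$.

Every barbell is the second half of a triple, so the two local systems are isomorphic over every barbell. In particular, $n''=Gm''\tilde G^{-1}$ for some changes of frame $G,\tilde G$. By \eqref{half} and Proposition \ref{P:pos}, both restrict to the same scalar on $U_\Psi$, which we may take to be $1$. Then $G=1$, because $P_0m''P$ maps onto $V_0$. After changing the frame at $d$, we have $n''=m''$ as well. So the two local systems are isomorphic over the whole triple.

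\medskip\noindent\emph{Step 3.}
Consider the trivalent graph formed by a cycle of length $2g-2$ and the chords joining opposite vertices. At least three edges are needed to disconnect it, and three suffice only if they meet at a vertex. Take a pants decomposition of $\Sigma$ dual to this graph. Each pair of pants retracts onto a barbell. Each curve of the decomposition is the middle curve of a triple contained in the two adjacent pairs of pants.

By Step 2, the local systems are isomorphic over each pair of pants. By Lemma \ref{L:gen}, these isomorphisms are unique up to scalars. By Step 2 again, they agree up to a scalar along each curve of the decomposition. Hence $\cV^\dagger\simeq\cV\otimes\psi$ for a character $\psi:\pi\to\Lambda^\times$.

For every curve $c$, the operator $\psi(c)A_c$ is conjugate to $A_c$. So $\psi(c)$ is a root of unity and a ratio of two eigenvalues of $A_c$. Nonresonance gives $\psi(c)=1$. As curves generate $\pi$, the character $\psi$ is trivial.
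\end{proof}

\subsection{The case of genus two}

In genus two the closing arc of a barbell is unique up to twisting at its ends, and \eqref{const} requires a different argument.

\begin{proposition}\label{P:two}
Let $g=2$ and suppose that $\rho$ is not hyperelliptic. If $\Lambda=\C[\varepsilon]/(\varepsilon^2)$ and $\cV^\dagger$ reduces to $\cV$ modulo $\varepsilon$, then \eqref{const} holds for every triple.
\end{proposition}

We need some preparation. The curves of a triple cut $\Sigma$ into two pairs of pants, which are exchanged by $\iota$. We place the base points at fixed points of $\iota$. For an arc $e$, let $e^*$ be the reverse of $\iota(e)$. After twisting at the ends, which does not affect \eqref{const}, the arcs $e''$ and $e'^*$ meet only at the base point of $\eta$. Then $e'^*$, $e''^*$ and, after a small perturbation, $e_k^*$ are closing arcs. Put
\begin{equation}
f^{\alpha\beta}(t):=(m'tm'')_{\alpha\beta},\qquad h^{\alpha\beta}(t):=\bigl(m(e''^*)\,t\,m(e'^*)\bigr)_{\beta\alpha}.
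\end{equation}
At $t=A_\eta^k$, these are $m(e_k)_{\alpha\beta}$ and $m(e_k^*)_{\beta\alpha}$. By Proposition \ref{P:pos}, their Newton polytope is the convex hull of $\Psi$. They are therefore irreducible, by Lemma \ref{L:irr}. This is the only place where \eqref{excl} is used.

Lemma \ref{L:zero}(i) with $|J|=2$ shows that no two rows, and no two columns, of the main block of a barbell are proportional. Consequently, two of the $f^{\alpha\beta}$ that share exactly one index are not proportional. The same holds for the $h^{\alpha\beta}$.

Call a pair $(\alpha,\beta)$ \emph{matched} if $f^{\alpha\beta}$ and $h^{\alpha\beta}$ are proportional.

\begin{lemma}\label{L:dich}
Either all pairs are matched in every triple, or in every triple each row and each column of $\Psi\times\Psi$ contains at most one matched pair.
\end{lemma}
\begin{proof}
For a barbell, define the matrix $M(e)$ by $M(e)_{\alpha\beta}:=m(e)_{\alpha\beta}/m(e^*)_{\beta\alpha}$. Let $\nu$ be the number of its columns up to proportionality. By homogeneity, $\nu$ does not depend on the barbell. The ratio of the coefficients of $\gamma(t)$ in $f^{\alpha\beta}$ and $h^{\alpha\beta}$ is $M(e'')_{\gamma\beta}/M(e'^*)_{\gamma\alpha}$. Hence
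\begin{equation}\label{match}
(\alpha,\beta)\text{ matched}\ \Longrightarrow\ \text{column $\beta$ of $M(e'')$ is proportional to column $\alpha$ of $M(e'^*)$.}
\end{equation}

Suppose that some triple has an unmatched pair $(\alpha,\beta)$. We claim that, for generic $t$, column $\beta$ of the matrix of ratios $f/h$ is proportional to no other column $\beta'$. Otherwise, for every $\alpha'\neq\alpha$,
\[
f^{\alpha\beta}\,h^{\alpha\beta'}\,h^{\alpha'\beta}\,f^{\alpha'\beta'}=h^{\alpha\beta}\,f^{\alpha\beta'}\,f^{\alpha'\beta}\,h^{\alpha'\beta'} .
\]
By unique factorization, $f^{\alpha\beta}$ would be proportional to $h^{\alpha'\beta'}$. This is impossible for two different values of $\alpha'$, and $|\Psi|\geq3$. The claim follows.

The matrix of ratios equals $M(e_k)$ at $t=A_\eta^k$, so $\nu>1$. By \eqref{match}, no $\beta$ is then matched with every $\alpha$. The claim thus applies to all columns, and $\nu=|\Psi|$. Now \eqref{match} gives the second alternative.
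\end{proof}

\begin{proof}[Proof of Proposition \ref{P:two}]
The local system $(\iota^*\cV)^*$ has the same conjugacy class of holonomy as $\cV$ along every curve. In the dual frames, its transport along $e_k$ is the transpose of $m(e_k^*)$. If all pairs were matched, it would satisfy \eqref{const}, and $\rho$ would be hyperelliptic by Proposition \ref{P:glue}. So the second alternative of Lemma \ref{L:dich} holds.

Choose frames of $\cV^\dagger$ that reduce to those of $\cV$, and write $q(e)_{\alpha\beta}=1+\varepsilon\,\xi(e)_{\alpha\beta}$. Let $f+\varepsilon\dot f$ and $h+\varepsilon\dot h$ be the analogues of $f$ and $h$ for $\cV^\dagger$. Applying \eqref{star} to all $e_k$ gives
\[
\dot f^{\alpha\beta}h^{\alpha\beta}+f^{\alpha\beta}\dot h^{\alpha\beta}=0 .
\]
If $(\alpha,\beta)$ is unmatched, then $f^{\alpha\beta}$ divides $\dot f^{\alpha\beta}$. Comparing Newton polytopes shows that the quotient is a constant. So $\xi(e')_{\alpha\gamma}+\xi(e'')_{\gamma\beta}$ does not depend on $\gamma$.

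The unmatched pairs form a connected bipartite graph on two copies of $\Psi$, because $|\Psi|\geq3$. Hence this sum is independent of $\gamma$ for all pairs. In particular, $\xi(e'')$ is \emph{additive}: it is a function of the row plus a function of the column. The same then holds for every barbell.

We can now change the frames so that $\xi(e')=\xi(e'')=0$. Then each $\dot f^{\alpha\beta}$ is a constant. For unmatched pairs it is divisible by $f^{\alpha\beta}$, so it vanishes. Thus the additive matrix $\xi(e_k)$ has at most one non-zero entry in each row and column. As $|\Psi|\geq3$, it is zero. This proves \eqref{const}.
\end{proof}

\subsection{Admissible subvarieties}

\begin{theorem}\label{T:sub}
Let $Z$ be admissible. If $g=2$, suppose that it contains a representation that is not hyperelliptic. Then $Z=R$. Moreover, at a generic point, the generators of the twist flows and of conjugation span the tangent space of $R$.
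\end{theorem}
\begin{proof}
The generic point $\rho$ lies in $R^\circ$, and it is not hyperelliptic if $g=2$. Let $u\in Z^1(\pi,\fk)$ be a cocycle whose class is symplectically orthogonal to the generators of all twist flows. Then all class functions of the holonomies along curves have zero derivative in the direction $u$. These holonomies are regular, so their first order variations are tangent to their conjugacy classes.

Hence the local system $\cV^\dagger$ defined by $(1+\varepsilon u)\rho$ is of the kind considered above. By Propositions \ref{P:glue} and \ref{P:two}, it is isomorphic to $\cV\otimes\Lambda$. So $u$ is a coboundary with coefficients in $\End(V)$, and therefore also in the direct summand $\fk$. This proves the spanning statement.

The twist flow lines through $\rho$ lie in $Z$, because its holonomies along curves are nonresonant. As $\rho$ is a smooth point of $Z$, the set $Z$ contains a neighbourhood of $\rho$ in $R$. Theorem \ref{T:PX} gives $Z=R$.
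\end{proof}

\section{Dense orbits and invariant measures}\label{S:orb}

We can now state the main result. For $\rho\in R$, let $\cO\subset R$ be its orbit under conjugation and $\Aut^+(\pi)$.

\begin{theorem}\label{T:main}
Let $K$ be a compact, simply connected, simple Lie group of rank at least two, and let $g\geq2$. If $g=2$, assume that $K$ is not $\Sp(2)$ or $G_2$. For $\rho:\pi\to K$, the following are equivalent.
\begin{itemize}
\item[\textup{(1)}] The $\Gamma$-orbit of $[\rho]$ is dense in $X$.
\item[\textup{(2)}] The orbit $\cO$ is Zariski dense in $R$.
\item[\textup{(3)}] Conditions \textup{(D)}, \textup{(N)} and \textup{(H)} hold.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{T:main}}\label{ss:main}

It is clear that (1) implies (2).

\medskip\noindent$\bullet$ \emph{(2) implies (3).}
If (D) or (H) fails, then $\rho$ lies in a proper invariant algebraic subset, by Section \ref{S:back}. For (N), fix a resonance locus $\mathcal N$ and finitely many curves whose twists generate $\Gamma$. The representations that send one of these curves into $\mathcal N$ form an algebraic subset. It is proper, as one sees from representations with values in $T$. So some $\rho\circ\varphi$ lies outside it. The images of the chosen curves under $\varphi$ have the property required in (N).

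\medskip\noindent$\bullet$ \emph{(3) implies (2).}
Let $Z$ be an irreducible component of the Zariski closure of $\cO$ that contains $\rho$. It is preserved by conjugation and by a subgroup $\Gamma'\subset\Gamma$ of finite index. Call a curve $c$ \emph{bad} if there is a $\chi$ with $\rho'(c)\in K_\chi$ for all $\rho'\in Z$.

Suppose that $c$ is not bad. Choose $\rho'\in Z$, lying on no other component, with $\rho'(c)$ nonresonant. The twists of $\rho'$ along $c$ lie in the Zariski closure of $\cO$. They form the image of the irreducible set $T$, so they all lie in $Z$. In particular, $\tau_c\rho'\in Z$. The only component through this point is $\tau_cZ$, so $\tau_cZ=Z$.

The group $\Gamma'$ has finitely many orbits on curves. So a single resonance locus contains $\rho(c)$ for all bad $c$. By (N), the twists about the other curves generate $\Gamma$. Hence $Z$ is invariant. Since $\Gamma$ is transitive on curves, no curve is bad. Thus $Z$ is admissible, and $Z=R$ by Theorem \ref{T:sub}.

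\medskip\noindent$\bullet$ \emph{(2) implies (1).}
By what precedes, Theorem \ref{T:sub} applies to $Z=R$. So there are curves $c_1,\dots,c_N$ and a non-empty, conjugation invariant, Zariski open set $\Omega_0\subset R^\circ$ with the following property: finitely many twist flows along the $c_j$, together with conjugation, span the tangent space at each point of $\Omega_0$.

For each $j$, choose standard generators of $\pi$ whose first two members are a curve $d_j$ and $c_j$. Let $\Omega\subset K\times K$ be the Zariski open set of Lemma \ref{L:U}. By Selberg's lemma there is an integer $p\geq1$ such that every torsion element of $\rho(\pi)$ has order dividing $p$. Consider the conditions
\begin{equation}\label{open}
\rho'\in\Omega_0,\qquad(\rho'(d_j),\rho'(c_j))\in\Omega,\qquad\rho'(d_j)^p\neq1,\qquad j=1,\dots,N .
\end{equation}
Each defines a non-empty Zariski open subset of the irreducible set $R$. So some $\rho'\in\cO$ satisfies all of them, and then every $\rho'(d_j)$ has infinite order.

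Let $S$ be the closure of $\cO$ in the ordinary topology. Choose $a\neq0$ in the Lie algebra of the closed group generated by $\rho'(d_1)$. The twists of $\rho'$ along $d_1$ by $\exp(za)$, $z\in\R$, belong to $S$. By Lemma \ref{L:U}, their holonomy along $c_1$ is nonresonant for all but countably many $z$. By analyticity, any holonomy that is nonresonant, or of infinite order, at $z=0$ remains so for all but countably many $z$. The conditions \eqref{open} persist for small $z$. We can therefore repeat this step for $j=2,\dots,N$. We arrive at a point $\rho''\in S\cap\Omega_0$ at which all $\rho''(c_j)$ are nonresonant.

Apply the chosen twist flows to $\rho''$ in succession, and then conjugate. For almost all values of the times, the holonomies along the $c_j$ are nonresonant at every stage, again by analyticity. The result then lies in $S$. As $S$ is closed, this holds for all times. The map so obtained is a submersion at the origin, since $\rho''\in\Omega_0$. Thus $S$ has non-empty interior, and $S=R$ by Theorem \ref{T:PX}. \qed

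\subsection{Invariant measures}

\begin{theorem}\label{T:meas}
Let $K$ and $g$ be as in Theorem \ref{T:main}, and let $c$ be a curve. Let $\mu$ be a $\Gamma$-invariant Borel probability measure on $X$. Suppose that, for $\mu$-almost every $[\rho]$, conditions \textup{(D)} and \textup{(H)} hold and $\rho(c)$ is nonresonant. Then $\mu$ is the normalized symplectic volume.
\end{theorem}
\begin{proof}
Lift $\mu$ and the symplectic volume to conjugation invariant measures on $R$. By invariance, the holonomy along every curve is nonresonant almost everywhere. So (N) holds almost everywhere, and almost every orbit is dense.

Let $F$ be a continuous function on $R$, and let $\Phi_s$ be a twist flow along a curve $c'$. At almost every point, the Birkhoff averages of $F$ and of $F\circ\Phi_s$ under $\tau_{c'}$ converge to the same limit, namely the mean of $F$ over the torus of twists. Integrating, we see that $\Phi_s$ preserves $\mu$.

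The twist flows and conjugation also preserve the lifted volume, and their generators span the tangent spaces of the set $\Omega_0$ of \S\ref{ss:main}. On $\Omega_0$, the density of $\mu$, regarded as a distribution, is annihilated by these vector fields. It is therefore locally constant. Countably many translates of $\Omega_0$ cover $\mu$-almost all of $R$. So $\mu$ is absolutely continuous, and Theorem \ref{T:PX} completes the proof.
\end{proof}

\subsection{Special unitary groups}\label{ss:SU}

An element of $\SU(n)$ with eigenvalues $x_1,\dots,x_n$ is nonresonant if $\prod_i x_i^{k_i}=1$ holds only for integers $k_1=\dots=k_n$. Recall that the twists about the $2g+1$ Humphries curves generate $\Gamma$ \cite[\S4.4]{FM}.

\begin{corollary}\label{C:SU}
Let $n\geq3$, and let $\rho:\pi\to\SU(n)$ be irreducible, with nonresonant holonomy along each Humphries curve. If $g=2$, suppose also that the trace along some separating simple closed curve is not real. Then the orbit of $[\rho]$ is dense in $X$.
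\end{corollary}
\begin{proof}
Condition (N) is clear, and (H) follows from \eqref{hyp}. The identity component of the closure of $\rho(\pi)$ contains the holonomies along the Humphries curves, and these curves normally generate $\pi$. So the closure is connected and has maximal rank. Such a subgroup of $\SU(n)$ is conjugate to a group of all block diagonal matrices of some shape. Irreducibility gives (D).
\end{proof}

\begin{remark}
Condition (H) cannot be omitted. For $g=2$, the group $\pi$ consists of the words of even length in
\[
\langle x_1,\dots,x_6\mid x_i^2=1,\ x_1\cdots x_6=1\rangle .
\]
The involution $\iota$ acts as conjugation by $x_2$, and the Humphries curves are the $x_ix_{i+1}$ with $1\leq i\leq5$. Let $A,B\in\SU(n)$ be symmetric matrices, where $n\geq3$, and let $\sigma$ be complex conjugation on $\C^n$. Then $\sigma_1:=A\sigma$ and $\sigma_2:=\sigma B$ are antiunitary involutions. The assignment
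\[
(x_1,\dots,x_6)\longmapsto(\sigma_1,\ \sigma,\ \sigma_2,\ \sigma_2\sigma\sigma_2,\ \sigma_2,\ \sigma_1)
\]
defines a representation $\rho:\pi\to\SU(n)$ with $\rho\circ\iota=\bar\rho$. Its holonomies along the Humphries curves are $A$, $B$, $B$, $B^{-1}$ and $(AB)^{-1}$. For almost all symmetric $A,B$, these are nonresonant and $\rho$ is irreducible. Then (D) and (N) hold, as in the proof of Corollary \ref{C:SU}. However, $\rho$ is hyperelliptic, so its orbit is not dense.
\end{remark}

\section{Summary and open problems}\label{S:end}

We have shown that an orbit can fail to be dense for only three reasons: a non-dense image, a persistent resonance along simple closed curves, or the hyperelliptic symmetry in genus two. Several questions are left open.

\begin{enumerate}
\item For $\Sp(2)$ and $G_2$ in genus two, our argument shows that (D), (N) and (H) are necessary. We have not proved that they are sufficient. The weight polygons of these groups are non-trivial Minkowski sums, so Lemma \ref{L:irr} does not apply.
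\item Can (N) be weakened to the requirement that no resonance locus contains the holonomies along all curves?
\item The orbit closures inside the resonant and hyperelliptic loci remain to be classified.
\item We have not treated surfaces with boundary, nor groups that are not simple or not simply connected.
\end{enumerate}

\appendix
\section{Three technical lemmas}\label{S:app}

The first lemma was used in genus two.

\begin{lemma}\label{L:irr}
Suppose that $K\neq\Sp(2),G_2$. Then every Laurent polynomial on $T_\C$ whose Newton polytope is the convex hull $\Pi$ of $\Psi$ is irreducible.
\end{lemma}
\begin{proof}
The polytope $\Pi$ is a simplex of dimension at least $2$, a cross-polytope of dimension at least $3$, the $24$-cell, or one of the Gosset polytopes $2_{21}$, $3_{21}$, $4_{21}$. In each case all its two-dimensional faces are triangles. Its edge vectors are roots, and none is a long root of type $C$. So they are primitive in the weight lattice.

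The Newton polytope of a factor is a Minkowski summand of $\Pi$. It rescales each edge of $\Pi$ by a number in $[0,1]$. These numbers agree on the edges of each triangle, and hence on all edges. By primitivity, their common value is $0$ or $1$. So in any factorization one factor is a monomial.
\end{proof}

The second lemma creates a nonresonant holonomy by twisting. It is essential that the open set does not depend on the direction of the twist.

\begin{lemma}\label{L:U}
There is a non-empty Zariski open set $\Omega\subset K\times K$ with the following property. If $(A,B)\in\Omega$ and $a\in\fk\setminus\{0\}$ is fixed by $\mathrm{Ad}_A$, then $B\exp(za)$ is nonresonant for all but countably many $z\in\R$.
\end{lemma}
\begin{proof}
Put $G:=K_\C$ and $\mathcal Y:=G/T_\C\times T_\C^{\mathrm{reg}}$. The map $(kT_\C,h)\mapsto khk^{-1}$ is a finite \'etale covering of the regular semisimple set of $G$. Given $y\in\mathcal Y$ over $B$ and $a\in\ft_\C$, lift the path $B\exp(za)$ through $y$. Let $\ell(z)\in\ft_\C$ be a logarithm of its second component. Call $y$ \emph{exceptional} if $\chi(\ell(z))$ is constant near $z=0$ for some non-zero $a\in\ft_\C$ and some non-zero $\chi\in\ft_\C^*$.

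The derivatives of $\chi(\ell(z))$ at $z=0$ are regular functions of $y$, homogeneous in $a$ and linear in $\chi$. Since projective spaces are complete, the exceptional points form a Zariski closed subset of $\mathcal Y$. We show that it is proper.

Fix a nonresonant $h\in T$. Put $x:=\sum_{\theta>0}(E_\theta+E_{-\theta})$, where $\theta$ runs over the positive roots and $(E_\theta,\theta^\vee,E_{-\theta})$ is an $\mathfrak{sl}_2$-triple. At the point $y_\epsilon:=(\exp(\epsilon x)T_\C,h)$, we have
\begin{equation}\label{pert}
\ell(z)=\log h+za+2\epsilon^2\sum_{\theta>0}\frac{\sinh p_\theta\,\sinh q_\theta}{\sinh(p_\theta+q_\theta)}\,\theta^\vee+O(\epsilon^3),
\end{equation}
where $p_\theta:=\theta(\log h)/2$ and $q_\theta:=z\theta(a)/2$. Indeed, $\ell$ is invariant under conjugation of $x$ by $T_\C$. So there is no linear term, and the quadratic term can be computed in each root subgroup $\mathrm{SL}_2$ separately. There, half the trace equals $\cosh p\cosh q+\cosh(2\epsilon)\sinh p\sinh q$, which gives \eqref{pert}.

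Suppose that all $y_\epsilon$ are exceptional, with unit vectors $a_\epsilon,\chi_\epsilon$. Differentiate twice in $z$, divide by $\epsilon^2$, and let $\epsilon\to0$ along a suitable sequence. We obtain non-zero $a,\chi$ for which
\begin{equation}\label{poles}
\sum_{\theta>0}\chi(\theta^\vee)\,\frac{\sinh p_\theta\,\sinh q_\theta}{\sinh(p_\theta+q_\theta)}
\end{equation}
is an affine function of $z$.

The roots with $\theta(a)\neq0$ span $\ft_\C^*$. Indeed, every other root is either orthogonal to all of them or lies in their span, and the root system is irreducible. So $\theta(a)\chi(\theta^\vee)\neq0$ for some $\theta>0$. The corresponding term of \eqref{poles} has a pole at each of the infinitely many $z$ with $\theta(\log h+za)\in2\pi\mathrm{i}\Z$. If another positive root $\theta'$ shared two of these poles, then a non-zero integral combination of $\theta$ and $\theta'$ would vanish on $a$ and be trivial on $h$. This is excluded by the choice of $h$. So \eqref{poles} has poles, a contradiction.

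Let $G'\subset G$ be the Zariski closure of the union of the image of the exceptional set and the complement of the regular semisimple set. It is a proper subvariety, invariant under conjugation by $T$. The pairs conjugate to some $(t,B)\in T\times K$ with $t$ singular or $B\in G'$ form a semialgebraic set of dimension less than $2\dim K$. Let $\Omega$ be the complement of its Zariski closure. For $(A,B)\in\Omega$, the analytic path $B\exp(za)$ lies in no $K_\chi$. So it meets each $K_\chi$ for a discrete set of $z$.
\end{proof}

The last lemma shows that (H) is necessary for density.

\begin{lemma}\label{L:nothyp}
If $g=2$, then some representation is not hyperelliptic.
\end{lemma}
\begin{proof}
Take two curves that meet once, at a fixed point of $\iota$, and let $A,B$ be their holonomies. The involution $\iota$ inverts both based loops. Suppose that $\rho$ is hyperelliptic and that $A,B$ generate a dense subgroup. The isomorphism $\iota^*\cV\simeq\cV^*$ then gives an automorphism of the image of $K$ in $\mathrm{GL}(V)$ that inverts $A$ and $B$. It is an involution. If $A$ and $B$ are close to the identity, their logarithms lie in its $(-1)$-eigenspace $\mathfrak p\subset\fk$.

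The involutions of $\fk$ form finitely many conjugacy classes. Each class has dimension $\dim\mathfrak p$, and $\dim\mathfrak p\leq(\dim K+r)/2$. So these pairs lie in a set of dimension at most $3(\dim K+r)/2$. This is less than $2\dim K$, since $\dim K>3r$ for $r\geq2$. On the other hand, almost every pair generates a dense subgroup, and every pair occurs in some representation.
\end{proof}

\end{document}
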